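\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Log}{Log}

\begin{document}

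\begin{abstract}
We compute the free energy of the six-vertex model in the ferroelectric regime $\Delta>1$, for all horizontal and vertical fields. This proves a Bethe ansatz prediction that goes back to Sutherland, Yang and Yang in 1967. A degeneration gives the cumulant generating function of the current of the asymmetric simple exclusion process on a large ring, at every density and asymmetry. Both quantities have a singularity of exponent $5/3$ at the stochastic point. As in the construction of the $q$-Hahn asymmetric exclusion process, we treat a system with parameter $q$ together with its inverted copy. The pair is described by one nonlinear integral equation on a circle, which we solve without locating the Bethe roots.
\end{abstract}

\title{The ferroelectric six-vertex model in an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
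\tableofcontents

\section{Introduction}

Our aim is to prove the Bethe ansatz formula for the free energy of the ferroelectric six-vertex model in an external field. The formula was announced in \cite{Yang,SYY} and worked out in \cite{Nolden,BS}. These derivations assume that the Bethe roots of the dominant eigenvalue condense on an arc of the complex plane, whose shape is itself unknown. There are three reasons to want a proof:
\begin{enumerate}
\item The Legendre transform of the free energy is the surface tension, which is the input of the variational problem for limit shapes.
\item The model contains the stochastic six-vertex model \cite{GS,BCG}, and the formula shows how this Kardar-Parisi-Zhang (KPZ) system sits inside an equilibrium phase diagram.
\item A limit of the formula gives the cost of an atypically large current in the asymmetric simple exclusion process (ASEP).
\end{enumerate}

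\subsection{The six-vertex model and ASEP on a ring}\label{subsec:results}
Consider a row of $N$ vertices with periodic boundary conditions, whose edges may be occupied by paths going up and to the right. There are six types of vertices: empty, full, crossed vertically, crossed horizontally, a turn from the bottom to the right, and a turn from the left to the top. Give them positive weights $\omega_1,\dots,\omega_6$, in this order. External fields are included in these weights. The transfer matrix sums the product of the weights over the horizontal edges, given the occupied vertical edges below and above the row. It preserves their number $n$. The \emph{ferroelectric regime} is
$$\Delta=\frac{\omega_1\omega_2+\omega_3\omega_4-\omega_5\omega_6}{2\sqrt{\omega_1\omega_2\omega_3\omega_4}}>1.$$
Up to a reflection, the transfer matrix on $n$ paths then equals $\omega_1^Ne^{\mu n}\,T$ for some $\mu\in\R$, where $T$ has weights
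\begin{equation}\label{eq:weights}
1,\quad e^{\gamma},\quad b_1,\quad b_2e^{\gamma},\quad (1-b_1)e^{\gamma},\quad 1-b_2,\qquad\text{with}\quad b_2=\frac{1-u}{1-qu},\quad b_1=qb_2,
\end{equation}
for some $q,u\in(0,1)$ and $\gamma\in\R$ (see Section \ref{subsec:normal}). Here $2\Delta=q^{1/2}+q^{-1/2}$. The parameters $\gamma$ and $\mu$ are the horizontal and vertical fields, and $\gamma=0$ is the stochastic six-vertex model. We denote by $\Lambda_{N,n}(u,\gamma)$ the largest eigenvalue of $T$.

The answer is expressed through a linear equation on the circle $\TT=\R/2\pi\Z$. Write $\av{g}=\frac1{2\pi}\int_{-\pi}^{\pi}g(\ph)\,d\ph$ and
$$(\K g)(\ph)=\frac{1}{2\pi}\int_{-\pi}^{\pi}\kk(\ph-\ph')g(\ph')\,d\ph',\qquad \kk(\ph)=2\sum_{k\geqslant1}\frac{q^k}{1-q^k}\cos k\ph .$$
For $r>0$ and $\beta\in(0,\pi)$, there is a unique triple $(\Omega,\rho,c)$, with $\rho,c\in\R$ and $\Omega:\TT\to\C$ continuous and vanishing outside $(-\beta,\beta)$, such that
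\begin{equation}\label{eq:linear}
\Omega(\ph)+(\K\Omega)(\ph)=\log(1+re^{i\ph})-i\rho\ph+c,\qquad|\ph|\leqslant\beta
\end{equation}
(Lemma \ref{lem:exist}). The logarithm is the principal one.

\begin{theorem}\label{thm:main}
Fix $q,u\in(0,1)$. The map $(r,\beta)\mapsto(\rho,\av{\Omega})$ is a bijection from $(0,\infty)\times(0,\pi)$ onto $(0,1)\times(0,\infty)$. For every $\gamma\in\R$, if $N\to\infty$ and $n/N\to\rho\in(0,1)$, then $N^{-1}\log\Lambda_{N,n}(u,\gamma)$ converges to a limit $f(\rho,\gamma)$. For $\gamma>0$,
\begin{equation}\label{eq:f}
f(\rho,\gamma)=\frac1{2\pi}\int_{-\beta}^{\beta}\Omega(\ph)\,\frac{re^{i\ph}}{u+re^{i\ph}}\,d\ph,
\end{equation}
where $(r,\beta)$ is the preimage of $(\rho,\gamma)$. For $\log q\leqslant\gamma\leqslant0$ we have $f(\rho,\gamma)=\rho\gamma$, and for $\gamma<\log q$ we have $f(\rho,\gamma)=\gamma-(1-\rho)\log q+f(1-\rho,\log q-\gamma)$.
\end{theorem}

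\begin{corollary}\label{cor:torus}
Let $Z_{N,M}$ be the partition function on the $N\times M$ torus, and set $f(0,\gamma)=\max(0,\gamma+\log b_2)$ and $f(1,\gamma)=\max(\gamma,\log b_1)$. Then
$$\lim_{N\to\infty}\lim_{M\to\infty}\frac{\log Z_{N,M}}{NM}=\log\omega_1+\max_{0\leqslant\rho\leqslant1}\big(f(\rho,\gamma)+\mu\rho\big).$$
\end{corollary}

Now consider ASEP with $n$ particles on $\Z/N\Z$, with jumps to the right at rate $1$ and to the left at rate $q$. Let $Y_s$ be the total displacement of the particles up to time $s$. The limit $E_{N,n}(\gamma)=\lim_{s\to\infty}s^{-1}\log\mathbb{E}[e^{\gamma Y_s}]$ is the largest eigenvalue of the matrix $\mathcal{L}_\gamma$ obtained from the generator by multiplying the off-diagonal entries of right and left jumps by $e^{\gamma}$ and $e^{-\gamma}$.

\begin{theorem}\label{thm:asep}
Fix $q\in(0,1)$ and $\gamma\in\R$. If $n/N\to\rho\in(0,1)$, then $N^{-1}E_{N,n}(\gamma)$ converges to a limit $\mathsf{e}(\rho,\gamma)=\mathsf{e}(\rho,\log q-\gamma)$. It vanishes for $\log q\leqslant\gamma\leqslant0$. For $\gamma>0$, with $(r,\beta)$ as above,
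\begin{equation}\label{eq:e}
\mathsf{e}(\rho,\gamma)=\frac{1-q}{2\pi}\int_{-\beta}^{\beta}\Omega(\ph)\,\frac{re^{i\ph}}{(1+re^{i\ph})^2}\,d\ph.
\end{equation}
\end{theorem}

Both limits are singular at the stochastic point, which is the conical point of \cite{BS}.

\begin{theorem}\label{thm:cone}
Let $\chi=\rho(1-\rho)$ and $\tau=\rho/(\rho+u(1-\rho))$. As $\gamma\downarrow0$,
\begin{align*}
f(\rho,\gamma)&=\tau\gamma+\tfrac15\,\tau(1-\tau)(\tau-\rho)\,(3\pi/\chi)^{2/3}\,\gamma^{5/3}+O(\gamma^2),\\
\mathsf{e}(\rho,\gamma)&=(1-q)\big(\chi\gamma+\tfrac15(3\pi)^{2/3}\chi^{4/3}\gamma^{5/3}\big)+O(\gamma^2).
\end{align*}
\end{theorem}

The second expansion matches the tail of the KPZ scaling function found in \cite{DL,DA}, and predicted for ASEP in \cite{LK}.

Let us recall the closest earlier results. For $\Delta<1$ and zero horizontal field the Bethe roots lie on a fixed line or circle. Their condensation is proved in \cite{Koz,DKKMT}, and the free energy is computed in \cite{DKKMT}. The case $q=0$, where the Bethe equations essentially decouple, was solved by Derrida and Lebowitz \cite{DL} for the totally asymmetric exclusion process (TASEP), and by de Gier, Kenyon and Watson \cite{dGKW} for the five-vertex model. For $\Delta>1$, Aggarwal \cite{Agg} confirmed the part of the predicted phase diagram that concerns the Gibbs states attached to the stochastic point. On the line, atypically small currents are treated in \cite{QT} for TASEP and in \cite{DZ} for ASEP. For atypically large currents, \cite{OT} gives non-matching bounds for TASEP. We know of no earlier proof of \eqref{eq:f} or \eqref{eq:e} for $q\in(0,1)$.

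\begin{remark}
We do not treat $\Delta\leqslant1$. We also make no claim about Gibbs states, or about large deviations of space-time trajectories.
\end{remark}

\subsection{Inversion and Bethe ansatz solvability}
Barraquand and Corwin \cite{BC} run the $q$-Hahn jump rule together with the rule obtained by inverting its parameters, which moves particles the other way. The two rules are diagonalized by the same Bethe vectors, and can therefore be used at the same time. This idea suggests an analogous pairing here. As in \cite{BC}, we prove that a circle is a steep-descent contour through a series whose terms all have one sign. No statement of \cite{BC} is used as an input.

On a ring, the inverted copy of our system is formed by the holes, whose asymmetry is $q^{-1}$. The Bethe equations of either copy alone lead to an unknown complex arc. The two copies together lead to a factorization problem on a circle. The proof goes as follows.
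\begin{enumerate}
\item A solution of a nonlinear integral equation on a circle factorizes into a function $Q_-$ for the particles and a function $Q_+$ for the holes. The zeros of $Q_-$ solve the Bethe equations (Lemma \ref{lem:factor}).
\item The formal limit of this equation is \eqref{eq:linear}. Its solution has a real part which is strictly monotone along each half of the circle (Proposition \ref{prop:steep}).
\item This monotonicity yields, by a contraction argument, an exact solution for large $N$ (Proposition \ref{prop:solution}).
\item Analytic continuation from $q=0$ shows that this solution describes the \emph{largest} eigenvalue (Proposition \ref{prop:perron}).
\end{enumerate}

Several ingredients have a history. The bilinear relation between $Q_-$ and $Q_+$ is the quantum Wronskian of \cite{BLZ,PS}. For ASEP, it was turned into a closed functional equation by Prolhac \cite{Pro}, following \cite{PM}; see also \cite{LP}. Nonlinear integral equations for Bethe states go back to \cite{KBP}, and deformation arguments to \cite{YY}. The following points are, to our knowledge, new.
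\begin{itemize}
\item The functional equation is solved in \cite{Pro} as a power series in a parameter $B$. We solve it for values of $B$ that exceed the radius of convergence by a factor exponential in $N$.
\item On a circle, the real and imaginary parts of the limiting equation decouple. The real part selects an arc and the imaginary part selects the radius.
\item Both copies are needed to recover the eigenvalue: $Q_+$ controls it when $u$ is inside the circle, and $Q_-$ when $u$ is outside.
\end{itemize}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects properties of two convolution operators. Section \ref{sec:model} contains the facts on the transfer matrix and the integral equation. Section \ref{sec:limit} studies \eqref{eq:linear} and derives the expansions of Theorem \ref{thm:cone}. Theorems \ref{thm:main} and \ref{thm:asep} are proved in Section \ref{sec:asymptotics}.

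\section{Preliminaries on the Poisson kernel}\label{sec:prelim}

In this section $q\in[0,1)$. We write $\|\cdot\|$ for the supremum norm, $J=[-\beta,\beta]$ and $J^c=\TT\setminus J$. The operator $\K$ multiplies $e^{ik\ph}$ by $q^{|k|}/(1-q^{|k|})$ for $k\neq0$, and kills constants. Its kernel is smooth, even, and analytic in $q\in(-1,1)$. Let $P$ be the convolution with the Poisson kernel $p(\ph)=(1-q^2)/(1-2q\cos\ph+q^2)$, which multiplies $e^{ik\ph}$ by $q^{|k|}$. Then
\begin{equation}\label{eq:PK}
(I-P)\K g=Pg-\av{g},\qquad\|\K g\|\leqslant\|\kk\|\av{|g|},
\end{equation}
and $P$ maps $\log(1+re^{i\ph})$ to $\log(1+qre^{i\ph})$ when $r\leqslant1$. For $0<\ph<\pi$, set
\begin{equation}\label{eq:s}
s_r(\ph)=\frac{r\sin\ph}{1+2r\cos\ph+r^2}=-\partial_\ph\log|1+re^{i\ph}|=r\,\partial_r\arg(1+re^{i\ph}).
\end{equation}
Since $r+r^{-1}$ decreases on $(0,1]$, the quantity $s_r(\ph)$ is strictly increasing in $r\in[0,1]$.

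\begin{lemma}\label{lem:operators}
\begin{enumerate}
\item[(a)] The equation $g+\K(\one_Jg)=h$ is uniquely solvable in $C(J)$, and also in $C(\TT)$. Its solution satisfies $\int_J|g|^2\leqslant\Re\int_Jh\bar g$ and $\|g\|\leqslant(1+\|\kk\|)\|h\|$.
\item[(b)] The operator $g\mapsto P(\one_{J^c}g)$ has norm less than $1$ on bounded functions.
\item[(c)] $P$ preserves the odd functions that are nonnegative on $(0,\pi)$, and the even functions that are nondecreasing on $[0,\pi]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first inequality in (a) holds because $\K$ is positive semidefinite. It gives $\av{\one_J|g|}\leqslant\|h\|$, hence the second inequality by \eqref{eq:PK}. Solvability follows from the Fredholm alternative. Part (b) holds since $p>0$ and $\av{p}=1$. The first claim of (c) follows from $p(\ph-\ph')\geqslant p(\ph+\ph')$ for $\ph,\ph'\in(0,\pi)$. The second is the first one applied to the distributional derivative.
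\end{proof}

\section{The transfer matrix and the two-sided equation}\label{sec:model}

\subsection{Normal form and elementary bounds}\label{subsec:normal}
If $\Delta>1$ then $\omega_1\omega_2\neq\omega_3\omega_4$. Complementing the horizontal edges and reflecting the ring exchanges $\omega_1$ with $\omega_4$ and $\omega_2$ with $\omega_3$. So we may assume $\omega_1\omega_2>\omega_3\omega_4$. The equations
$$b_1b_2=\frac{\omega_3\omega_4}{\omega_1\omega_2},\qquad(1-b_1)(1-b_2)=\frac{\omega_5\omega_6}{\omega_1\omega_2}$$
give $b_1+b_2=2\Delta\sqrt{b_1b_2}$, and have a solution $0<b_1<b_2<1$. Put $q=b_1/b_2$, $u=(1-b_2)/(1-b_1)$, $e^{\gamma}=\omega_4/(\omega_1b_2)$ and $e^{\mu}=\omega_2/(\omega_1e^{\gamma})$. A row has equally many turns of each kind, and $n$ vertices whose bottom edge is occupied. Hence the transfer matrix is $\omega_1^Ne^{\mu n}T$.

Let $1\leqslant n\leqslant N-1$. The matrix $T$ is irreducible with positive diagonal. Thus $\Lambda=\Lambda_{N,n}$ is a simple eigenvalue, real-analytic in $(q,\gamma)\in(0,1)\times\R$. By comparing entries, $N^{-1}\log\Lambda$ is locally Lipschitz in $(u,\gamma)$, uniformly in $N$ and $n$.

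\begin{lemma}\label{lem:elementary}
\begin{enumerate}
\item[(a)] $\Lambda_{N,n}(u,\gamma)=e^{N\gamma}q^{n-N}\Lambda_{N,N-n}(u,\log q-\gamma)$.
\item[(b)] If $\gamma\geqslant0$, then $\Lambda\geqslant\max(1,e^{N\gamma}b_2^N)$.
\item[(c)] $\Lambda/b_2^N$ is nondecreasing in $u$.
\item[(d)] If $\log q\leqslant\gamma\leqslant0$, then $(1-b_1)(1-b_2)e^{n\gamma}\leqslant\Lambda\leqslant2e^{n\gamma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), complement all edges and put the new weights in normal form. At $\gamma=0$, a row sum of $T$ is the trace of a product of $N$ stochastic $2\times2$ matrices, and equals $1+b_1^nb_2^{N-n}\in[1,2]$. The entries increase with $\gamma$, and the row with all horizontal edges occupied contributes $e^{N\gamma}b_2^{N-n}$ to the diagonal. This gives (b). Each weight in \eqref{eq:weights}, divided by $b_2$, is nonincreasing in $b_2$, and $b_2$ decreases with $u$. This gives (c).

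The upper bound in (d) holds at $\gamma=0$, and by (a) at $\gamma=\log q$. It holds in between because $\log\Lambda=\lim_M M^{-1}\log\operatorname{tr}T^M$ is convex in $\gamma$. The lower bound is the weight of translating a block of $n$ consecutive paths by one site.
\end{proof}

\subsection{Bethe ansatz solvability}
The next statement is the classical Bethe ansatz for the six-vertex model in a field \cite{Yang,SYY,Nolden}, written in our variables; see \cite{Res} for the algebraic derivation. It is the only result about the model that we quote. It does not assert that the vector is nonzero.

\begin{proposition}\label{prop:bethe}
Let $y_1,\dots,y_n\in\C\setminus\{0,u,1,q^{-1}\}$ be distinct, with $y_i\neq qy_j$ for all $i,j$, and let $Q(t)=\prod_j(t-y_j)$. Assume that for all $i$,
\begin{equation}\label{eq:bethe}
(1-qy_i)^Nq^nQ(y_i/q)+e^{N\gamma}(1-y_i)^NQ(qy_i)=0.
\end{equation}
For $1\leqslant x_1<\dots<x_n\leqslant N$, put
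$$\psi(x)=e^{-\gamma\sum_ix_i}\sum_{\sigma\in S_n}\prod_{i<j}\frac{y_{\sigma(j)}-qy_{\sigma(i)}}{y_{\sigma(j)}-y_{\sigma(i)}}\prod_{i=1}^n\left(\frac{1-qy_{\sigma(i)}}{1-y_{\sigma(i)}}\right)^{x_i}.$$
Then $\sum_{x'}T(x,x')\psi(x')=\lambda\psi(x)$, where $x$ is the configuration below the row and
\begin{equation}\label{eq:TQ}
\lambda\,Q(u)=q^nQ(u/q)+e^{N\gamma}b_2^N\,Q(qu).
\end{equation}
\end{proposition}

\begin{corollary}\label{cor:small}
Fix $N$ and $n$. If $q$ and all the $|y_j|$ are small enough, then $\lambda=\Lambda$ in Proposition \ref{prop:bethe}.
\end{corollary}
\begin{proof}
The sum over $\sigma$ is an antisymmetric holomorphic function divided by the Vandermonde determinant. It is therefore holomorphic in $(q,y)$ near the origin. At $q=0$ it tends, as $y\to0$, to $\sum_\sigma\prod_{i<j}y_{\sigma(j)}/(y_{\sigma(j)}-y_{\sigma(i)})=1$. So $\Re\psi(x)>0$ for all $x$. Pairing with the positive left eigenvector of $T$ gives $\lambda=\Lambda$.
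\end{proof}

\subsection{The two-sided equation}
Let $\X$ be the real Banach space of continuous $W:\TT\to\C$ with $W(-\ph)=\overline{W(\ph)}$. Given $r>0$, we identify $\TT$ with the circle $|t|=r$ through $t=-re^{i\ph}$. The Laurent coefficients $W_k=\av{Wt^{-k}}$ are then real. Put $V(t)=(1-t)^N(-t)^{-n}$.

\begin{definition}
A \emph{solution} with parameters $(q,r,B)$, where $B>0$, is a function $W\in\X$ such that
\begin{equation}\label{eq:NLIE}
e^{W}=1+B\,V\,e^{-\K W}.
\end{equation}
It is \emph{regular} if the linearization $g\mapsto g+(1-e^{-W})\K g$ is invertible on $\X$. To a solution we associate
$$Q_-(t)=\exp\sum_{k<0}\frac{W_kt^k}{1-q^{|k|}},\qquad Q_+(t)=\exp\sum_{k>0}\frac{W_kt^k}{1-q^{k}}.$$
\end{definition}

\begin{lemma}\label{lem:factor}
Let $W$ be a solution with $q\in(0,1)$ and $e^{-W_0}q^n<1$. Then $Q(t)=t^nQ_-(t)$ is a monic real polynomial of degree $n$ with all its zeros in $|t|<r$. The function $Q_+$ is entire and has no zeros in $|t|\leqslant r$. For all $t\neq0$,
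\begin{equation}\label{eq:wronskian}
e^{W_0}Q_-(t)Q_+(t)-Q_-(t/q)Q_+(qt)=B\,V(t).
\end{equation}
Every nonzero root of $Q$ satisfies \eqref{eq:bethe} with $\gamma=W_0/N$.
\end{lemma}
Relation \eqref{eq:wronskian} is preserved by the inversion $t\to1/t$, provided that $Q_-$ is exchanged with $Q_+$ and $n$ with $N-n$. This is the sense in which it couples the system to its inverted copy.
\begin{proof}
The function $\K W$ is holomorphic in $qr<|t|<r/q$, so by \eqref{eq:NLIE} $W$ is holomorphic near the circle. Thus $Q_+$ is holomorphic and zero-free near $\{|t|\leqslant r\}$, and so is $Q_-$ near $\{|t|\geqslant r\}\cup\{\infty\}$. On the circle,
\begin{equation}\label{eq:oncircle}
e^{\K W}=Q_-(t/q)Q_+(qt),\qquad e^{W+\K W}=e^{W_0}Q_-(t)Q_+(t),
\end{equation}
which gives \eqref{eq:wronskian} there. Solving \eqref{eq:wronskian} for $Q_-(t)$ continues $Q_-$ to $0<|t|<r$, one annulus at a time. Solving it for $Q_+(t)$ continues $Q_+$ to $\C$. Now
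$$Q(t)=e^{-W_0}\,\frac{q^nQ(t/q)Q_+(qt)+(-1)^nB(1-t)^N}{Q_+(t)}.$$
Hence $|Q(t)|\leqslant\eta|Q(t/q)|+C$ for small $t$, with some $\eta<1$. So $Q$ is bounded near $0$, and thus entire. Since $Q(t)\sim t^n$ at infinity, it is a monic polynomial of degree $n$.

Let $y\neq0$ be a root. At $t=y$ and $t=qy$, \eqref{eq:wronskian} reads $Q_-(y/q)Q_+(qy)=-BV(y)$ and $e^{W_0}Q_-(qy)Q_+(qy)=BV(qy)$. Since $Q_+(qy)\neq0$, we get $Q_-(y/q)V(qy)+e^{W_0}Q_-(qy)V(y)=0$, which is \eqref{eq:bethe}.
\end{proof}

\section{The limiting equation and the Bethe ansatz prediction}\label{sec:limit}

Equation \eqref{eq:linear} is what remains of \eqref{eq:NLIE} if $W\approx N\Omega$, and if the second term on the right of \eqref{eq:NLIE} dominates on $J$ and is negligible on $J^c$. We now check that this picture is consistent. In this section $q\in[0,1)$.

\begin{lemma}\label{lem:exist}
Equation \eqref{eq:linear} has a unique solution $(\Omega,\rho,c)$. It depends continuously on $(q,r,\beta)$, and $\Omega\in\X$. Replacing $r$ by $1/r$ replaces $(\Omega(\ph),\rho,c)$ by $(\Omega(-\ph),1-\rho,c+\log r)$.
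\end{lemma}
\begin{proof}
A solution is $C^1$ on $J$, and $g=\Omega'$ satisfies
\begin{equation}\label{eq:derivative}
g+\K(\one_Jg)=i\left(\frac{re^{i\ph}}{1+re^{i\ph}}-\rho\right)\ \text{ on }J,\qquad\int_Jg=0.
\end{equation}
By Lemma \ref{lem:operators}(a), the first equation gives $g=g_0-i\rho g_1$, where $g_1$ corresponds to the right-hand side $1$ and $\int_Jg_1>0$. So the second equation determines $\rho$. It is real because $g_0(-\ph)=-\overline{g_0(\ph)}$. Conversely, integrating $g$ from $-\beta$ gives a function $\Omega\in\X$ that solves \eqref{eq:linear} with a real constant $c$. Continuity is seen by rescaling $J$ to $[-1,1]$. The last claim follows from $\log(1+re^{-i\ph})=\log r-i\ph+\log(1+r^{-1}e^{i\ph})$.
\end{proof}

We extend $\Omega|_J$ to $|\ph|<\pi$ by setting
$$\eps(\ph)=\log(1+re^{i\ph})-i\rho\ph+c-(\K\Omega)(\ph).$$
Thus $\Omega=\one_J\eps$ and $\eps(\pm\beta)=0$. The next two propositions are proved in Section \ref{subsec:technical}.

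\begin{proposition}\label{prop:steep}
The circle is steep-descent for the even function $\Re\eps$. More precisely, with $r_*=\min(r,1/r)$,
$$-\Re\eps'(\ph)\geqslant s_{r_*}(\ph)-s_{qr_*}(\ph)>0\qquad\text{for }0<\ph<\pi.$$
\end{proposition}

\begin{proposition}\label{prop:parameters}
For fixed $(q,\beta)$, the map $r\mapsto\rho$ is an increasing bijection from $(0,\infty)$ onto $(0,1)$. Its inverse $r(q,\beta,\rho)$ is jointly continuous. For fixed $(q,\rho)$ and $r=r(q,\beta,\rho)$, the number $\av{\Omega}$ is positive, tends to $0$ as $\beta\to0$, and tends to $\infty$ as $\beta\to\pi$.
\end{proposition}

\subsection{Comparison with the classical formula}
Let $r<1$. Then $\eps'$ is a smooth periodic function. Differentiate the definition of $\eps$, apply $I-P$, and use \eqref{eq:PK} together with $\av{\Omega'}=0$. This gives
\begin{equation}\label{eq:classical}
\eps'=\partial_\ph\log\frac{1+re^{i\ph}}{1+qre^{i\ph}}+P(\one_{J^c}\eps').
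\end{equation}
This is the usual linear equation for the density of Bethe roots \cite{Nolden,BS}. One obtains it by taking logarithms in \eqref{eq:bethe} and formally moving the arc of roots, with its endpoints fixed, onto $J^c$. The density is $i\eps'\,d\ph/2\pi$. For $u>r$, a comparison of Fourier coefficients shows that \eqref{eq:f} is the integral of $\log\frac{u-qt}{u-t}$ against this density, as predicted. We shall use \eqref{eq:classical}, but not this interpretation.

\subsection{Expansion at the stochastic point}
\begin{proof}[Proof of Theorem \ref{thm:cone}, given Theorems \ref{thm:main} and \ref{thm:asep}]
By Proposition \ref{prop:parameters} and continuity, $\gamma\to0$ forces $\beta\to0$. For $\beta\leqslant\pi/2$ the right-hand side of \eqref{eq:derivative} is bounded uniformly in $r$, so Lemma \ref{lem:operators}(a) gives $\|\Omega\|=O(\beta)$. Since $\kk$ is smooth and even, $(\K\Omega)'=O(\beta^3)$ on $J$. With $m=r/(1+r)$, we get on $J$
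$$\Omega'(\ph)=i(m-\rho)-m(1-m)\ph-\tfrac i2m(1-m)(1-2m)\ph^2+O(\beta^3).$$
The condition $\int_J\Omega'=0$ yields $m-\rho=\frac16\chi(1-2\rho)\beta^2+O(\beta^3)$. With $\sigma=\log\frac{\rho}{1-\rho}$, it follows that
$$\log r=\sigma+\tfrac16(1-2\rho)\beta^2+O(\beta^3),\qquad\Omega(\ph)=\tfrac\chi2(\beta^2-\ph^2)\big(1+\tfrac i3(1-2\rho)\ph\big)+O(\beta^4).$$
In particular $\gamma=\av{\Omega}=\chi\beta^3/(3\pi)+O(\beta^5)$. Note that $\int_J\ph^2(\beta^2-\ph^2)=\frac{\beta^2}5\int_J(\beta^2-\ph^2)$. So for $G$ analytic near $\sigma$, a Taylor expansion gives
$$\av{\Omega\,G(\log r+i\ph)}=\gamma G(\sigma)+\frac{\gamma\beta^2}{10}\big((1-2\rho)G'(\sigma)-G''(\sigma)\big)+O(\beta^6).$$
For $G(x)=e^x/(u+e^x)$, we have $G(\sigma)=\tau$ and the bracket equals $2\tau(1-\tau)(\tau-\rho)$. For $G(x)=e^x/(1+e^x)^2$, we have $G(\sigma)=\chi$ and the bracket equals $2\chi^2$. It remains to substitute $\beta^2=(3\pi\gamma/\chi)^{2/3}(1+O(\beta^2))$.
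\end{proof}

\section{Asymptotic analysis}\label{sec:asymptotics}

Fix $q_*\in(0,1)$, $\beta\in(0,\pi)$ and a compact interval $\mathcal{I}\subset(0,1)$, and assume $n/N\in\mathcal{I}$. For $q\in[0,q_*]$, let $r=r(q,\beta,n/N)$, let $\Omega,c,\eps$ be as in Section \ref{sec:limit}, and put $B=r^ne^{Nc}$. Since $n$ is an integer, $e^{N\eps}$ is a continuous function on $\TT$, and
\begin{equation}\label{eq:BV}
BV=e^{N\eps+N\K\Omega}.
\end{equation}
The constants below depend only on $q_*$, $\beta$ and $\mathcal{I}$. Let $d(\ph)=\big||\ph|-\beta\big|$. By Proposition \ref{prop:steep} and compactness, there are $\kappa,K>0$ such that
\begin{equation}\label{eq:signs}
\Re\eps\geqslant\kappa d\ \text{ on }J,\qquad\Re\eps\leqslant-\kappa d\ \text{ on }J^c,\qquad|\eps|\leqslant Kd\ \text{ where }d\leqslant\tfrac{\pi-\beta}2.
\end{equation}

\subsection{An exact solution for large $N$}

\begin{proposition}\label{prop:solution}
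For $N$ large enough and all $q\in[0,q_*]$, there is a regular solution $W$ with parameters $(q,r,B)$, depending continuously on $q$, such that
$$\|W-N\Omega\|\leqslant C,\qquad|W|\leqslant C|e^{N\eps}|\ \text{ on }J^c.$$
\end{proposition}
\begin{proof}
Choose $\delta\in(0,1/4]$ with $(2K/\kappa+1)\delta\leqslant1$. For $D\in\X$ with $\|D\|\leqslant\delta$, let
$$z_D=e^{-N\eps-D}\ \text{ on }J,\qquad z_D=e^{N\eps+D}\ \text{ on }J^c.$$
By \eqref{eq:signs}, $|z_D|\leqslant e^{\delta-\kappa Nd}$. Where $\kappa Nd\geqslant2\delta$, this gives $|z_D|\leqslant e^{-\delta}$. Elsewhere, for $N$ large, $|N\eps+D|\leqslant1$ and so $\Re z_D>0$. Hence $z_D$ stays in a fixed compact set disjoint from $(-\infty,-1]$. The principal logarithm $R(D)=\Log(1+z_D)$ therefore satisfies
\begin{equation}\label{eq:R}
|R(D)|\leqslant C|z_D|\leqslant Ce^{-\kappa Nd},\qquad|R(D)-R(\tilde D)|\leqslant Ce^{-\kappa Nd}\|D-\tilde D\|.
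\end{equation}
Note that $\av{e^{-\kappa Nd}}\leqslant C/N$. By \eqref{eq:PK} and Lemma \ref{lem:operators}(a), the map
$$D\mapsto-(I+\K\one_J)^{-1}\K R(D)$$
sends the ball $\|D\|\leqslant\delta$ of $\X$ into the ball of radius $C/N$, with Lipschitz constant at most $C/N$. For $N$ large it has a unique fixed point $D$. The map depends continuously on $q$, hence so does $D$.

Set $W=\one_J(N\eps+D)+R(D)$. This function is continuous at $\pm\beta$, because $\eps(\pm\beta)=0$ and $D+\Log(1+e^{-D})=\Log(1+e^{D})$. On the whole circle, $e^{W}=1+e^{N\eps+D}$. The fixed point equation says that $\K W=N\K\Omega-D$. With \eqref{eq:BV}, this gives $BVe^{-\K W}=e^{N\eps+D}$, so $W$ is a solution. The two bounds follow from \eqref{eq:R}.

Finally let $M=1-e^{-W}$. Then $|M-\one_J|=|z_D/(1+z_D)|$, whose mean is at most $C/N$. If $g+M\K g=0$, then $h=\K g$ satisfies $h+\K(\one_Jh)=-\K((M-\one_J)h)$. Thus $\|h\|\leqslant C\|h\|/N$, so $h=0$ and $g=0$. As $M\K$ is compact, $W$ is regular.
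\end{proof}

\subsection{Identification of the largest eigenvalue}

\begin{proposition}\label{prop:perron}
Let $N$ be large, and let $W$ be the solution of Proposition \ref{prop:solution} at $q=q_*$. Put $\gamma_N=W_0/N$, $\Lambda(u)=\Lambda_{N,n}(u,\gamma_N)$ and $\theta(u)=e^{W_0}q^nb_2(u)^N$. Then $\gamma_N=\av{\Omega}+O(1/N)>0$, and for all $u\in(0,1)$,
\begin{align}
\Lambda(u)Q_-(u)&=Q_-(u/q)+\theta(u)Q_-(qu),\label{eq:TQminus}\\
\Lambda(u)Q_+(qu)&=e^{W_0}Q_+(u)+e^{-W_0}\theta(u)Q_+(q^2u).\label{eq:TQplus}
\end{align}
\end{proposition}
\begin{proof}
The estimate on $\gamma_N$ follows from Proposition \ref{prop:solution}, and shows that Lemma \ref{lem:factor} applies. Fix $N$, $n$ and $u$, and write $\rho=n/N$.

\textbf{A path of regular solutions.} At $q=0$ we have $\K=0$. Any continuous logarithm of $1+BV$ in $\X$ is then a regular solution. Moreover \eqref{eq:linear} is explicit: for $\beta'\in(0,\pi)$,
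$$r(0,\beta',\rho)=\frac{\sin\rho\beta'}{\sin(1-\rho)\beta'},\qquad B(\beta')=r^n|1+re^{i\beta'}|^{-N}.$$
These expressions extend continuously to $\beta'=0$. Consider the following path of parameters.
\begin{enumerate}
\item With $q=0$ and $r=\rho/(1-\rho)$, increase $B$ from a small value $B_0$ to $B(0)$.
\item With $q=0$, increase $\beta'$ from $0$ to $\beta$.
\item Increase $q$ from $0$ to $q_*$, as in Proposition \ref{prop:solution}.
\end{enumerate}
On the circle, $|V|$ is strictly decreasing in $|\ph|$. So along the first two pieces, $|BV|=1$ can occur only at $\ph=\pm\beta'$ (with $\beta'=0$ on the first piece), and there $BV=1$. Thus $1+BV$ never vanishes, and its logarithm can be followed continuously in $\X$ from the principal one at $B_0$. At the end of the second piece it agrees with the solution of Proposition \ref{prop:solution}, since both are continuous logarithms of $1+BV$ that are real at $\ph=0$. We obtain a continuous path $(\pi_s,W^s)$, $0\leqslant s\leqslant1$, of parameters $\pi_s=(q,r,B)$ and regular solutions.

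\textbf{Analytic continuation.} Equation \eqref{eq:NLIE} is real-analytic in $(W,q,r,B)$ for $|q|<1$. By the implicit function theorem, each $W^s$ extends to a real-analytic family of solutions on a ball $U_s\subset\R^3$ centred at $\pi_s$. This family is locally unique. For each of its members, let $\hat Q(t)$ be the polynomial part of the Laurent series of $t^nQ_-(t)$ at infinity. The coefficients of $\hat Q$ are analytic on $U_s$, and $\hat Q=Q$ whenever Lemma \ref{lem:factor} applies. The function
$$\Xi_s=\Lambda_{N,n}(u,W_0/N)\,\hat Q(u)-q^n\hat Q(u/q)-e^{W_0}b_2^N\,\hat Q(qu)$$
is real-analytic on the convex set $U_s\cap\{q>0\}$. Call $s$ \emph{good} if $\Xi_s$ vanishes identically. For $s'$ close to $s$, local uniqueness shows that $\Xi_{s'}=\Xi_s$ near $\pi_{s'}$. By the identity theorem, goodness is thus locally constant in $s$.

We claim that $s=0$ is good if $B_0$ is small. At $\pi_0$ we have $e^{W_0}Q_-Q_+=1+B_0V$. So $\hat Q=t^nQ_-$, and its roots are the $n$ zeros of $(-t)^n+B_0(1-t)^N$ inside the circle. They are simple, nonzero, and of size $O(B_0^{1/n})$. For parameters close to $\pi_0$ with $q>0$, Lemma \ref{lem:factor} applies, and the roots of $Q$ meet the hypotheses of Proposition \ref{prop:bethe} and Corollary \ref{cor:small}. Then \eqref{eq:TQ} says that $\Xi_0=0$. This proves the claim. Hence $s=1$ is good, which is \eqref{eq:TQminus}.

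\textbf{The inverted copy.} Multiply \eqref{eq:TQminus} by $Q_+(qu)$, and apply \eqref{eq:wronskian} at $t=u$ and at $t=qu$. The terms containing $B$ cancel, because $\theta(u)V(qu)=e^{W_0}V(u)$. What remains is \eqref{eq:TQplus} multiplied by $Q_-(u)$. Since $Q_-$ has finitely many zeros, \eqref{eq:TQplus} follows by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:elementary}(a) and (d), it is enough to treat $\gamma>0$. By Proposition \ref{prop:parameters} and the intermediate value theorem, $(\rho,\gamma)$ has at least one preimage $(r,\beta)$. Fix one, and let $\Omega$ be the corresponding solution of \eqref{eq:linear}. Take $q_*=q$, let $n/N\to\rho$, and write $r_N=r(q,\beta,n/N)$. The solution $W$ on the circle of radius $r_N$ satisfies
\begin{equation}\label{eq:convergence}
r_N\to r,\qquad\gamma_N\to\gamma,\qquad\|W/N-\Omega\|\to0.
\end{equation}
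By the Lipschitz bound of Section \ref{subsec:normal}, we may replace $\gamma$ by $\gamma_N$. Since \eqref{eq:f} is continuous in $u$, the same bound allows us to assume $u\neq r$. In view of \eqref{eq:convergence}, it then suffices to prove
\begin{equation}\label{eq:goal}
\log\Lambda(u)=\av{W\frac{t}{t-u}}+O(1).
\end{equation}
Define $F_+(u)=e^{W_0}Q_+(u)/Q_+(qu)$ and $F_-(u)=Q_-(u/q)/Q_-(u)$. Expanding $t/(t-u)$ in a geometric series gives
\begin{equation}\label{eq:cauchy}
\av{W\frac{t}{t-u}}=\begin{cases}\log F_+(u),&0<u<r_N,\\ \log F_-(u),&u>r_N.\end{cases}
\end{equation}

\textbf{Inside the circle.} Take $N$ so large that $q^n\leqslant1/4$. We claim that for all $u\in(0,1)$,
\begin{equation}\label{eq:Fplus}
Q_+(u)>0\qquad\text{and}\qquad\tfrac12\Lambda(u)\leqslant F_+(u)\leqslant\Lambda(u).
\end{equation}
Since $F_+(0)=e^{W_0}\geqslant1$, we have $Q_+>0$ and $F_+\geqslant1/2$ on some interval $[0,u_1]$. For $u<\min(1,u_1/q)$, equation \eqref{eq:TQplus} reads
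$$\Lambda(u)=F_+(u)+\theta(u)/F_+(qu).$$
By Lemma \ref{lem:elementary}(b), $\theta(u)\leqslant q^n\Lambda(u)$ and $\Lambda(u)\geqslant1$. Hence \eqref{eq:Fplus} holds for these $u$, and in particular $F_+(u)\geqslant1/2$. Iterating proves the claim. With \eqref{eq:cauchy}, this proves \eqref{eq:goal} for $u<r$.

\textbf{Outside the circle.} Let $r<u<1$, so that $r_N<u$ for large $N$. For $r_N\leqslant x<1$, equation \eqref{eq:wronskian} gives $F_-(x)=F_+(x)(1-G(x))$, where
$$|G(x)|=\frac{Be^{-W_0}}{Q(x)h(x)},\qquad h(x)=\frac{Q_+(x)}{(1-x)^N}.$$
It is enough to show that $G(u)\to0$. By \eqref{eq:oncircle}, $G(r_N)=1-e^{-W}$ evaluated at $\ph=\pi$. This is $O(e^{-\kappa(\pi-\beta)N})$ by Proposition \ref{prop:solution} and \eqref{eq:signs}. The roots of $Q$ lie in $|t|<r_N$, so $Q(u)\geqslant Q(r_N)>0$. Next, $h(x)/h(qx)=e^{-W_0}F_+(x)/b_2(x)^N$ for $0<x<1$. By \eqref{eq:Fplus} and Lemma \ref{lem:elementary}(c), the value of this ratio at $q^ku$ is at least half its value at $q^kr_N$. Therefore, for every $\ell\geqslant1$,
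$$\frac{h(u)}{h(r_N)}\geqslant2^{-\ell}\,\frac{h(q^{\ell}u)}{h(q^{\ell}r_N)}.$$
Since $\|W\|\leqslant CN$, we have $|\log h(x)|\leqslant CNx$ for $0\leqslant x\leqslant r_N/2$. The choice $\ell=\lceil\sqrt N\rceil$ gives $h(u)\geqslant e^{-o(N)}h(r_N)$. Thus $|G(u)|\leqslant e^{o(N)}|G(r_N)|\to0$, and \eqref{eq:goal} follows.

\textbf{Uniqueness of the preimage.} We have proved \eqref{eq:f} for every preimage of $(\rho,\gamma)$ and every $u\in(0,1)$. As a function of $u$, the right-hand side of \eqref{eq:f} is the Cauchy transform of $\Omega$ on the arc $\{-re^{i\ph}:|\ph|\leqslant\beta\}$. Its jump across the interior of this arc is nonzero, by Proposition \ref{prop:steep}. The complement of two such arcs is connected. So two preimages give the same holomorphic function, hence the same arc, and they coincide. \qed

\begin{proof}[Proof of Corollary \ref{cor:torus}]
By the Perron-Frobenius theorem, the inner limit equals
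$$\log\omega_1+\max_{0\leqslant n\leqslant N}N^{-1}(\log\Lambda_{N,n}+\mu n).$$
So it suffices to extend the convergence in Theorem \ref{thm:main} to $\rho\in\{0,1\}$. A row has at most $2n$ vertices that are neither empty nor crossed horizontally, and at most two rows join two given configurations. Hence
$$\max\big(b_1^n,e^{N\gamma}b_2^{N-n}\big)\leqslant\Lambda_{N,n}\leqslant2\tbinom Nn\,C^n\max(1,b_2e^{\gamma})^N.$$
This settles $\rho=0$. The case $\rho=1$ follows from Lemma \ref{lem:elementary}(a).
\end{proof}

\subsection{Proof of Theorem \ref{thm:asep}}
On a ring, a configuration admits as many right jumps as left jumps. Reflection therefore gives $E_{N,n}(\gamma)=E_{N,n}(\log q-\gamma)$. The function $E_{N,n}$ is convex and vanishes at $0$. It is at least $-(1+q)$, which is the diagonal entry of a block of consecutive particles. This settles $\log q\leqslant\gamma\leqslant0$, and reduces the rest to $\gamma>0$. Comparing the entries of the nonnegative matrices $\mathcal{L}_\gamma+2NI$ shows that $E_{N,n}/N$ is locally Lipschitz in $\gamma$, uniformly in $N$ and $n$. So we may again replace $\gamma$ by $\gamma_N$.

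Fix $N$ and let $u\uparrow1$, so that $b_2\sim(1-u)/(1-q)$. The row without straight crossings shifts all paths by one site. A single vertical or horizontal crossing adds one left or right jump. Hence, on translation invariant functions, $T=e^{n\gamma_N}(I+b_2\mathcal{L}_{\gamma_N}+O(b_2^2))$. The Perron vectors of both matrices are translation invariant, so
$$\Lambda(u)=e^{n\gamma_N}\big(1+b_2E_{N,n}(\gamma_N)+o(b_2)\big).$$
Moreover $\theta(u)=O((1-u)^N)$. By \eqref{eq:TQminus} and \eqref{eq:TQplus}, up to an error of this order, $\Lambda(u)$ equals $F_-(u)$ if $r_N<1$ and $F_+(u)$ if $r_N\geqslant1$. On $J^c$ we have $|e^{\eps}|\leqslant1$ and $|e^{\eps}|\leqslant C|t-1|$, so Proposition \ref{prop:solution} gives
\begin{equation}\label{eq:nearone}
|W|\leqslant C|t-1|^2\qquad\text{on }J^c.
\end{equation}
We may thus differentiate \eqref{eq:cauchy} at $u=1$, even when $r_N=1$. This yields
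$$E_{N,n}(\gamma_N)=-(1-q)\av{W\frac{t}{(t-1)^2}}.$$
By \eqref{eq:nearone}, $J^c$ contributes $O(1)$. On $J$, $|t-1|$ is bounded below. Dividing by $N$ and using \eqref{eq:convergence} gives \eqref{eq:e}. \qed

\subsection{Proofs of the propositions about $\eps$}\label{subsec:technical}
Let $r<1$. By Lemma \ref{lem:operators}(b), equation \eqref{eq:classical} is solved by the uniformly convergent series
\begin{equation}\label{eq:neumann}
\eps'=\sum_{k\geqslant0}(P\one_{J^c})^k\,a,\qquad a=\partial_\ph\log\frac{1+re^{i\ph}}{1+qre^{i\ph}}.
\end{equation}
The operator $P\one_{J^c}$ is real, so it acts separately on $\Re a$ and $\Im a$.

\begin{proof}[Proof of Proposition \ref{prop:steep}]
For $r<1$, the function $-\Re a$ is odd and equals $s_r-s_{qr}>0$ on $(0,\pi)$. By Lemma \ref{lem:operators}(c), every term of the series for $-\Re\eps'$ is nonnegative on $(0,\pi)$. Keeping the first term gives the bound. The case $r=1$ follows by continuity, and the case $r>1$ from the symmetry in Lemma \ref{lem:exist}.
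\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parameters}]
\textbf{The density.} Let $r<1$. The definition of $\eps$ gives $\av{\eps'}=-i\rho$, while $\av{\one_J\eps'}=0$. Since $P$ is symmetric, \eqref{eq:neumann} yields
\begin{equation}\label{eq:rho}
\rho=-\av{\one_{J^c}\Im\eps'}=-\av{Z\,\Im a},\qquad Z=\sum_{k\geqslant0}(\one_{J^c}P)^k\one_{J^c}.
\end{equation}
By Lemma \ref{lem:operators}(b) and (c), $Z$ is bounded, even, and nondecreasing on $[0,\pi]$. It vanishes on $J$ and is at least $1$ on $J^c$. An integration by parts gives
$$\rho=\frac1\pi\int_{[\beta,\pi)}\big(\arg(1+re^{i\ph})-\arg(1+qre^{i\ph})\big)\,dZ(\ph).$$
The measure $dZ$ is positive, nonzero and independent of $r$. By \eqref{eq:s}, $r\partial_r$ of the integrand is $s_r-s_{qr}>0$. So $\rho$ is strictly increasing in $r\in(0,1)$, and it tends to $0$ as $r\to0$. By Lemma \ref{lem:exist}, $\rho$ is continuous and $\rho(1/r)=1-\rho(r)$. Hence $r\mapsto\rho$ is an increasing bijection. Its inverse is jointly continuous because $\rho$ is.

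\textbf{The field.} Put $X=\Re\eps$. By Proposition \ref{prop:steep}, $X>0$ inside $J$ and $X<0$ on $J^c$. So $\av{\Omega}=\av{\one_JX}>0$. As $\beta\to0$, \eqref{eq:derivative} and Lemma \ref{lem:operators}(a) give $\|\Omega\|=O(\beta)$, and hence $\av{\Omega}\to0$.

Now let $\beta\to\pi$. By symmetry we may assume $\rho\leqslant1/2$, that is $r\leqslant1$. The norm of $P\one_{J^c}$ tends to $0$, so eventually $Z\leqslant2\cdot\one_{J^c}$. If $r$ stayed away from $1$ along a sequence, then $a$ would be bounded and \eqref{eq:rho} would force $\rho\to0$. Thus $r\to1$. Apply $I-P$ to the real part of the definition of $\eps$. By \eqref{eq:PK},
$$X=\log\left|\frac{1+re^{i\ph}}{1+qre^{i\ph}}\right|+\av{\Omega}+P(\one_{J^c}X).$$
At $\ph=\beta$ the left-hand side vanishes and the last term is nonpositive. Therefore
$$\av{\Omega}\geqslant\log\left|\frac{1+qre^{i\beta}}{1+re^{i\beta}}\right|,$$
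which tends to $\infty$ as $(r,\beta)\to(1,\pi)$.
\end{proof}

\end{document}
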